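\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ee}{\varepsilon}
\newcommand{\mi}{\mathrm i}
\newcommand{\Ro}{\mathring R}
\newcommand{\Rb}{\mathring R_{\bar g}}
\newcommand{\nb}{\bar\nabla}
\newcommand{\Ee}{\operatorname{E}_8}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
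\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\title[Infinitely many $\nu$-stable Einstein metrics]{Infinitely many $\nu$-stable Einstein metrics on a single closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lauret and Tolcachier showed that the 112 stable Einstein manifolds found by Schwahn are also stable for Perelman's $\nu$-entropy. Each of them therefore attracts all nearby Ricci flows. One may hope that this property selects finitely many preferred Einstein metrics on any given closed manifold.

We prove that it does not. We construct closed manifolds carrying infinitely many pairwise non-homothetic $\nu$-stable Einstein metrics. On such a manifold the normalized Ricci flow has infinitely many attractors, and the $\nu$-entropy and the Yamabe functional have infinitely many local maxima. The metrics come from a general existence theorem for circle quotients of high Riemannian powers of a $\nu$-stable manifold. Its proof rests on elliptic estimates that are uniform in the dimension.
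\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Einstein manifold other than a round sphere, with $\Rc(g)=Eg$ and $E>0$. Two eigenvalues govern its stability. One is the smallest eigenvalue $\lambda_L$ of the Lichnerowicz Laplacian on TT-tensors, and the other is the smallest positive eigenvalue $\lambda_1$ of the Laplace-Beltrami operator (see \cite{CHI,CaoHe}). As in \cite{LT}, we call $g$
\begin{itemize}
\item \emph{H.stable} if $\lambda_L>2E$;
\item \emph{$\nu$-stable} if $\lambda_L>2E$ and $\lambda_1>2E$.
\end{itemize}
An H.stable metric is a local maximum of the Yamabe functional, and it is isolated among Einstein metrics up to homothety. By a theorem of Kr\"oncke \cite{Kr}, a $\nu$-stable metric is a local maximum of Perelman's $\nu$-entropy and is \emph{dynamically stable}: the normalized Ricci flow starting close enough to it converges, modulo diffeomorphisms, to a homothetic metric. The survey \cite[\S2]{SS} gives an account of these facts.

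For a long time the known stable examples with $E>0$ were locally symmetric \cite{Koiso,CaoHe}. Schwahn, Semmelmann and Weingart \cite{SSW} found a non-symmetric H.stable one, and Schwahn \cite{Schwahn} obtained a list of 112 standard homogeneous spaces. Lauret and Tolcachier \cite{LT} estimated $\lambda_1$ on these spaces and concluded that all of them are $\nu$-stable.

One reason to look for stable metrics is that the Einstein condition alone does not determine a best metric on a manifold, even up to finite ambiguity. Wang and Ziller \cite{WZ} found infinitely many pairwise non-homothetic Einstein metrics on $S^2\times S^3$, and B\"ohm \cite{Bohm} did the same on $S^5,\dots,S^9$. However, these constructions produce unstable metrics (see \cite{WW} and \cite{GHP,Verger}). This leads to the following question.
\begin{quote}
Does a closed manifold carry only finitely many stable Einstein metrics of positive scalar curvature, up to homothety?
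\end{quote}
To our knowledge this was open for both notions of stability. Our main result answers it in the negative.

\begin{theorem}\label{thm:main}
For every sufficiently large power $m$ of $2$, there is a closed manifold $N$ of dimension $248m-1$, with $\pi_1(N)\simeq\Z_{2m}$, which carries a sequence of pairwise non-homothetic $\nu$-stable Einstein metrics $\tilde g_1,\tilde g_2,\dots$. They satisfy
$$
\Rc(\tilde g_j)=\tfrac14\tilde g_j,\qquad \vol(N,\tilde g_j)\to0 .
$$
Their curvatures are uniformly bounded, and $\lambda_L$ and $\lambda_1$ exceed $2E=\frac12$ by an amount independent of $j$ and $m$.
\end{theorem}

\begin{corollary}\label{cor:main}
There are closed manifolds on which, modulo scaling and diffeomorphisms, the normalized Ricci flow has infinitely many attracting fixed points, and the $\nu$-entropy and the Yamabe functional have infinitely many local maxima.
\end{corollary}

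We now describe the construction. Suppose that $S^1\subset\mathbb C$ acts freely and isometrically on $(M,g)$, and let $m\geq2$ be a power of $2$. The torus $(S^1)^m$ acts freely on the Riemannian power $M^m$. Let $K$ be the group of isometries of $M^m$ generated by
\begin{equation}\label{eq:K}
\begin{aligned}
K_0&=\{(z,z^{-1},\dots,z,z^{-1}):z\in S^1\},\\
\tau(x_1,\dots,x_m)&=(x_2,\dots,x_m,\mi\cdot x_1).
\end{aligned}
\end{equation}
The map $\tau$ normalizes $K_0$, and $\tau^{2m}\in K_0$, so $K/K_0\simeq\Z_{2m}$. Every non-trivial subgroup of $K/K_0$ contains the class of $\tau^m=(\mi,\dots,\mi)$. This element lies in $(S^1)^m\smallsetminus K_0$, hence has no fixed point on $M^m/K_0$. Thus $K$ acts freely, and
$$
N_m:=M^m/K
$$
is a closed manifold. Its quotient metric $\bar g$ need not be Einstein or locally homogeneous.

\begin{theorem}\label{thm:quotient}
Let $(M,g)$ be a $\nu$-stable Einstein manifold with Einstein factor $E$. There is $\mu>0$ such that, for each $\kappa\geq1$, there are constants $m_0$ and $C$ with the following property. Consider any free isometric circle action on $M$ whose generator $X$ satisfies
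\begin{equation}\label{eq:kappa}
\max|X|\leq\kappa\min|X|,
\end{equation}
and any power $m\geq m_0$ of $2$. Then $N_m$ carries a metric $\tilde g$ such that
$$
\Rc(\tilde g)=E\tilde g,\qquad \lambda_L(\tilde g)>2E+\mu,\qquad\lambda_1(\tilde g)>2E+\mu,
$$
and $|\tilde g-\bar g|+|\nb\tilde g|+|\nb^2\tilde g|\leq Cm^{-1/2}$, where $\nb$ is the Levi-Civita connection of $\bar g$.
\end{theorem}

It is essential that $m_0$ does not depend on the length of the orbits. We apply Theorem~\ref{thm:quotient} to two-sided circle actions on the compact group $\Ee$, indexed by the solutions of the Pell equation $a^2-2b^2=1$. Their orbits become arbitrarily long, yet infinitely many of the actions are smoothly conjugate.

\begin{remark}
The inequality $\lambda_1>2E$ studied in \cite{LT} is what makes the existence proof work. The metric $\bar g$ misses the Einstein equation by $O(m^{-1/2})$. The inverse of the linearized operator on $M^m$ has norm $O(m^{E/\lambda_1})$ in the uniform topology. The product of these two quantities tends to zero exactly when $\lambda_1>2E$.
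\end{remark}

\begin{remark}
The element $\tau$ removes the unstable directions of $M^m$ that rescale the factors relative to each other. Our method therefore needs a non-trivial fundamental group, and we do not settle the question for simply connected manifolds. We also make no attempt to estimate $m_0$.
\end{remark}

Several ingredients are borrowed. The plan of finding infinitely many diffeomorphic circle quotients with shrinking volume is that of Wang and Ziller \cite{WZ}. Two-sided actions and their cohomology go back to Eschenburg \cite{Esch}. We fix the gauge as DeTurck \cite{DeT} does. Schauder estimates independent of the dimension are obtained by semigroups and interpolation, in the spirit of Cannarsa and Da Prato \cite{CDP}. The exponent $E/\lambda_1$ reflects the known mixing time of product diffusions \cite{BLY}.

\subsection*{Organization of the paper}
Section~\ref{sec:notation} fixes notation and records two elementary lemmas. Section~\ref{sec:powers} estimates the inverse of the linearized Einstein operator on $M^m$. Theorem~\ref{thm:quotient} is proved in Section~\ref{sec:quotients}, and Theorem~\ref{thm:main} in Section~\ref{sec:E8}.

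\section{Notations and conventions}\label{sec:notation}

\begin{notation}[Operators]
The Laplace-Beltrami operator $\Delta$ is non-negative. We identify vectors with $1$-forms and $2$-tensors with endomorphisms. The action $\Ro$ of the curvature on symmetric $2$-tensors is normalized by $\Ro g=\Rc(g)$. On an Einstein manifold we write
$$
L=\Delta_L-2E=\nabla^*\nabla-2\Ro .
$$
For a tensor field $T$, $|T|^2$ is the sum of the squares of all its components in an orthonormal frame, and $\|T\|=\sup|T|$.
\end{notation}

\begin{notation}[Riemannian powers]
Until the end of Section~\ref{sec:quotients}, we fix a $\nu$-stable manifold $(M,g)$ and a number $\kappa\geq1$, and put $\lambda_1=\lambda_1(M,g)$. We set
$$
P=M^m,\qquad \ee=m^{-1/2},\qquad\theta=2E/\lambda_1<1 .
$$
The projections are $\pi_i:P\to M$, and the metric of $P$ is $g_P=\sum_ig_i$ with $g_i=\pi_i^*g$. The letter $C$ denotes constants that may depend on $(M,g)$, on $\kappa$, on the ranks of the tensors and on the number of derivatives involved. \emph{They never depend on $m$ or on the circle action.}
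\end{notation}

The following terms keep track of this uniformity.

\begin{notation}[Admissible maps]
A tensor field $T$ on $P$ is \emph{tame} if $\|\nabla^jT\|\leq C$ for each $j\geq0$. A \emph{block tensor} is a sum $T=\sum_i\pi_i^*T_i$, where the $T_i$ are tensor fields on $M$ of the same positive rank and $\|\nabla^jT_i\|\leq C$ for each $j$. In that case $\nabla T$ is a block tensor and $\ee T$ is tame.

A linear map between tensor bundles of $P$ is \emph{admissible} if it is obtained, by a bounded number of sums and compositions, from the following operations:
\begin{enumerate}
\item[(a)] a permutation of slots;
\item[(b)] the product with a tame tensor, some of whose slots (possibly none or all) are contracted with slots of the argument;
\item[(c)] the same with a block tensor, provided that at least one of its slots is contracted and at least one is not.
\end{enumerate}
We write $S*T$ for any expression obtained from $S\otimes T$ by contracting slots of $S$ with slots of $T$.
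\end{notation}

By the Cauchy-Schwarz inequality, $|S*T|\leq|S||T|$. In (c), the summands $\pi_i^*T_i$ act on mutually orthogonal subspaces and have mutually orthogonal images. Hence every admissible map $B$ satisfies $|BT|\leq C|T|$. Adjoints and covariant derivatives of admissible maps are admissible. For instance, $\Ro$ is admissible. The trace is not, and we will have to avoid it.

\begin{notation}[H\"older norms]
We set $\|T\|_1=\|T\|+\|\nabla T\|$ and
\begin{align*}
\|T\|_{1/2}&=\sup_{0<\delta\leq1}\delta^{-1/2}\inf_{T'\in C^1}\big(\|T-T'\|+\delta\|T'\|_1\big),\\
\|T\|_{5/2}&=\|T\|_{1/2}+\|\nabla T\|_{1/2}+\|\nabla^2T\|_{1/2}.
\end{align*}
For each fixed $m$, these are equivalent to the usual $C^{0,1/2}$ and $C^{2,1/2}$ norms. Clearly $\|T\|\leq\|T\|_{1/2}\leq\|T\|_1$.
\end{notation}

\begin{lemma}\label{lem:product}
We have $\|S*T\|_{1/2}\leq C\|S\|_{1/2}\|T\|_{1/2}$. If $B$ is admissible, then $\|BT\|_{1/2}\leq C\|T\|_{1/2}$.
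\end{lemma}

\begin{proof}
Assume $\|S\|_{1/2}=\|T\|_{1/2}=1$. Given $\delta$, choose $T'$ with $\|T-T'\|\leq2\delta^{1/2}$ and $\|T'\|_1\leq2\delta^{-1/2}$. Then $\|T'\|\leq3$. Choose $S'$ in the same way. The tensors $S'*T'$ and $BT'$ are within $C\delta^{1/2}$ of $S*T$ and $BT$ respectively, and their $\|\cdot\|_1$ norms are at most $C\delta^{-1/2}$.
\end{proof}

We will also use a standard fact of perturbation theory.

\begin{lemma}\label{lem:kato}
Let $A_0\geq-b$ be a self-adjoint operator with compact resolvent on a complex Hilbert space with norm $|\cdot|$. Let $s>-b$ lie at distance at least $\mu>0$ from its spectrum, and let $r$ be the number of eigenvalues below $s$. There is $\eta>0$, depending only on $b,s,\mu$, such that the following holds for every $A=A_0+V$ with $|Vv|\leq\eta(|A_0v|+|v|)$.
\begin{enumerate}
\item[(i)] $A$ has exactly $r$ eigenvalues with real part $\leq s$, counted with algebraic multiplicity.
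\item[(ii)] Let $\Phi$ be a bounded linear map onto a finite-dimensional space $U$. If $\Phi A=A_U\Phi$ for an endomorphism $A_U$ whose eigenvalues have real part $\leq s$, then $\dim U\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the open rectangle $-b-\mu<\operatorname{Re}z<s$, $|\operatorname{Im}z|<\mu$. For $z\notin\Omega$ with $\operatorname{Re}z\leq s$, the spectral theorem bounds $(A_0-z)^{-1}$ and $A_0(A_0-z)^{-1}$ in terms of $b,s,\mu$. Thus $V(A_0-z)^{-1}$ has norm at most $\frac12$ if $\eta$ is small. The Riesz projection of $A_0+tV$ along $\partial\Omega$ is then continuous in $t\in[0,1]$, and so has constant rank $r$. This proves (i).

If $z$ is an eigenvalue of $A_U$, then $A-z$ is not onto, so $z\in\Omega$. Integrate $\Phi(z-A)^{-1}=(z-A_U)^{-1}\Phi$ along $\partial\Omega$. We find that $\Phi$ factors through the Riesz projection of $A$, which gives (ii).
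\end{proof}

\section{Spectral estimates for Riemannian powers}\label{sec:powers}

\subsection{Elliptic estimates independent of the dimension}

The curvature tensor of $P$ is a divergence-free block tensor, and $\Rc(g_P)=Eg_P$. The Ricci identity therefore gives
\begin{equation}\label{eq:comm}
\nabla^*\nabla(\nabla T)-\nabla(\nabla^*\nabla T)=B\,\nabla T
\end{equation}
for every tensor field $T$, with $B$ admissible. Indeed, $B\,\nabla T$ is a multiple of $E\nabla T$ plus terms in which two slots of the curvature tensor are contracted with $\nabla T$.

\begin{proposition}\label{prop:schauder}
Every symmetric $2$-tensor $k$ of class $C^{2,1/2}$ on $P$ satisfies
\begin{align}
\|k\|_{5/2}&\leq C\big(\|Lk\|_{1/2}+\|k\|\big),\label{eq:schauder}\\
\|\nabla k\|_{L^2}+\|\nabla^2k\|_{L^2}&\leq C\big(\|Lk\|_{L^2}+\|k\|_{L^2}\big).\label{eq:H2}
\end{align}
The second inequality also holds for functions, with $\Delta$ in place of $L$.
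\end{proposition}

\begin{proof}
Pairing \eqref{eq:comm} with $\nabla k$ gives $\|\nabla^2k\|_{L^2}^2\leq\|\nabla^*\nabla k\|_{L^2}^2+C\|\nabla k\|_{L^2}^2$. Moreover $\|\nabla k\|^2_{L^2}\leq\|\nabla^*\nabla k\|_{L^2}\|k\|_{L^2}$. Since $\Ro$ is admissible, \eqref{eq:H2} follows.

Let $v=e^{-t\nabla^*\nabla}T$. Iterating \eqref{eq:comm}, we get
$$
(\partial_t+\Delta)|\nabla^jv|^2\leq-2|\nabla^{j+1}v|^2+C\sum_{l\leq j}|\nabla^lv|^2 .
$$
Hence, for $0<t\leq1$, each of the functions
$$
\sum_{j=0}^3\frac{t^j}{j!}|\nabla^jv|^2,\qquad |v|^2+\sum_{j=1}^3\frac{t^{j-1}}{(j-1)!}|\nabla^jv|^2
$$
is a subsolution of $\partial_t+\Delta-C$. For $j=1,2,3$, the maximum principle yields
\begin{equation}\label{eq:smooth}
\|\nabla^jv\|\leq Ct^{-j/2}\|T\|,\qquad\|\nabla^jv\|\leq Ct^{-(j-1)/2}\|T\|_1 .
\end{equation}
Splitting $T=(T-T')+T'$ with $\delta=\sqrt t$, we deduce that
\begin{equation}\label{eq:smooth2}
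\|\nabla^jv\|\leq Ct^{1/4-j/2}\|T\|_{1/2}.
\end{equation}

Now take $T=\nabla^*\nabla k=Lk+2\Ro k$, so that
$$
k=e^{-\nabla^*\nabla}k+\int_0^1e^{-t\nabla^*\nabla}T\,dt .
$$
The first bound in \eqref{eq:smooth} gives $\|k\|_1\leq C(\|Lk\|+\|k\|)$. Consequently $\|T\|_{1/2}\leq C\beta$, where $\beta=\|Lk\|_{1/2}+\|k\|$. By \eqref{eq:smooth2}, $\|\nabla^2k\|\leq C\beta$.

Given $\delta\in(0,1]$, split the integral at $t=\delta^2$. By \eqref{eq:smooth2}, the part over $[0,\delta^2]$ contributes to $\nabla^2k$ a tensor of uniform norm at most $C\delta^{1/2}\beta$. The rest of $\nabla^2k$ has $\|\cdot\|_1$ norm at most $C\delta^{-1/2}\beta$. Thus $\|\nabla^2k\|_{1/2}\leq C\beta$, and \eqref{eq:schauder} follows.
\end{proof}

\subsection{The inverse of the linearized Einstein operator}

On $M$, a trace-free symmetric $2$-tensor is the sum of a TT-tensor and a tensor in the image of the conformal Killing operator. This operator intertwines the Hodge Laplacian with $\Delta_L$ (see \cite[\S2]{SS}). The Hodge Laplacian is at least $\lambda_1>2E$ on exact $1$-forms. It is at least $2E$ on coclosed $1$-forms, with equality only for Killing fields, which the conformal Killing operator annihilates. Since $\lambda_L>2E$, the operator $L$ is positive on trace-free tensors. Moreover, $M$ has no non-zero parallel $1$-forms. We can thus fix $\mu>0$ such that, on $M$,
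\begin{equation}\label{eq:mu}
\begin{gathered}
\lambda_1\geq2E+2\mu,\qquad \nabla^*\nabla\geq2\mu\ \text{ on $1$-forms},\\
L\geq2\mu\ \text{ on trace-free symmetric $2$-tensors}.
\end{gathered}
\end{equation}

Every symmetric $2$-tensor on $P$ splits orthogonally as
$$
T=\sum_if_i\,g_i+T',
$$
where the diagonal blocks $T'_{ii}$ are trace-free. We call $f=(f_1,\dots,f_m):P\to\R^m$ the \emph{scalar part} of $T$. The operator $L$ preserves this splitting and each block, and it acts as follows:
\begin{itemize}
\item on $f$, as $\Delta-2E$;
\item on $T'_{ii}$, as the operator $L$ of $M$ in the $i$-th variable, plus $\Delta$ in the others;
\item on $T'_{ij}$ with $i\neq j$, as $\nabla^*\nabla$ in the $i$-th and $j$-th variables, plus $\Delta$ in the others.
\end{itemize}
Hence \eqref{eq:mu} gives the next lemma.

\begin{lemma}\label{lem:spec}
On $P$, the operator $L$ equals $-2E$ on the span of $g_1,\dots,g_m$, and $L\geq2\mu$ on its orthogonal complement. In particular, $L$ is invertible.
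\end{lemma}

\begin{proposition}\label{prop:inverse}
Let $T$ be a continuous symmetric $2$-tensor on $P$ with scalar part $f$. Then
\begin{align}
\|L^{-1}T\|&\leq C\ee^{-\theta}\|T\|,\label{eq:inv1}\\
\|L^{-1}T\|&\leq C\big(\|T\|+\ee^{-1}\Lip(f)\big),\label{eq:inv2}
\end{align}
where $\Lip(f)$ is the Lipschitz constant of $f$ as a map into Euclidean space.
\end{proposition}

\begin{proof}
We normalize volume measures to have mass one, and let $p_t$ be the heat kernel of $M$.

We begin with $T'$. Consider the operators $L$ and $\nabla^*\nabla$ on $M$ appearing in \eqref{eq:mu}. Their heat kernels are bounded in norm by $Ce^{-\mu t}p_t(x,y)$. For $t\leq1$ this is the domination of semigroups \cite{HSU}. For $t\geq1$ it holds because the kernels are $O(e^{-2\mu t})$, while $p_t\geq1/C$. The heat kernel of $L$ on a block of $T'$ is a product of at most two such kernels and scalar heat kernels. Therefore
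$$
|e^{-tL}T'_{ij}|\leq Ce^{-\mu t}\,e^{-t\Delta}|T'_{ij}| .
$$
We square, apply Jensen's inequality and sum over $i,j$. This gives $\|e^{-tL}T'\|\leq Ce^{-\mu t}\|T'\|$, so $\|L^{-1}T'\|\leq C\|T\|$.

We turn to $f$, whose mean value we denote by $\bar f$. Since $\lambda_1(P)=\lambda_1>2E$,
\begin{equation}\label{eq:green}
(\Delta-2E)^{-1}f=-\frac{\bar f}{2E}+\int_0^\infty e^{2Et}\big(e^{-t\Delta}f-\bar f\big)\,dt .
\end{equation}
For $t\geq1$, the relative entropy of $p_t(x,\cdot)$ is at most
$$
\int_M(p_t(x,y)-1)^2dy=p_{2t}(x,x)-1\leq Ce^{-2\lambda_1t}.
$$
Relative entropy is additive on products. Thus the heat kernel measure of $P$ based at any point has entropy $\Ent\leq Cme^{-2\lambda_1t}$.

For a real function $\varphi$ on $P$, Pinsker's inequality gives
$$
|e^{-t\Delta}\varphi-\bar\varphi|\leq\|\varphi\|\sqrt{2\Ent}.
$$
Since $\Rc(g_P)=Eg_P$, the Bakry-\'Emery logarithmic Sobolev inequality and the transport inequality that it implies (see \cite{BG,BGL}) give
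$$
|e^{-t\Delta}\varphi-\bar\varphi|\leq\Lip(\varphi)\sqrt{2\Ent/E}.
$$
Applying both bounds to $\varphi=\langle f,w\rangle$ for all unit vectors $w\in\R^m$, we obtain
\begin{equation}\label{eq:mix}
\|e^{-t\Delta}f-\bar f\|\leq C\ee^{-1}e^{-\lambda_1t}\min\{\|f\|,\Lip(f)\}\qquad(t\geq1).
\end{equation}

The left-hand side of \eqref{eq:mix} is at most $2\|f\|$ for all $t\geq0$. Using this bound in \eqref{eq:green} for $t\leq1$, and \eqref{eq:mix} afterwards, proves \eqref{eq:inv2}. Using it instead up to the time $t_1=1+\lambda_1^{-1}\log(1/\ee)$ proves \eqref{eq:inv1}, because $e^{2Et_1}=C\ee^{-\theta}$.
\end{proof}

\section{Circle quotients}\label{sec:quotients}

This section proves Theorem~\ref{thm:quotient}. We rescale the generator $X$ so that $\max|X|=1$. The Killing fields of $M$ form a finite-dimensional space, so $\|\nabla^jX\|\leq C$ for each $j$. We write $N=N_m$.

\subsection{The quotient metric}

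The orbits of $K_0$ are tangent to the Killing field
$$
\hat X=\ee\,\big(X(x_1),-X(x_2),\dots,X(x_{m-1}),-X(x_m)\big),
$$
which $K$ preserves up to sign. We set
$$
\xi=\hat X/|\hat X|,\qquad F=\nabla\hat X/|\hat X| .
$$
We have $|\hat X|^2=\ee^2\sum_i|X(x_i)|^2\in[\kappa^{-2},1]$ by \eqref{eq:kappa}. It follows that:
\begin{itemize}
\item $\hat X$, $|\hat X|^{\pm1}$ and $\xi$ are tame;
\item $F^t\xi=\nabla\log|\hat X|$ is $\ee$ times a tame tensor;
\item composition with the endomorphism $F$ is $\ee$ times an admissible map.
\end{itemize}
In particular, the projection $\Pi$ of all slots of a tensor onto $\xi^\perp$ is admissible.

We identify tensors on $N$ with $K$-invariant tensors $h$ on $P$ satisfying $\Pi h=h$. Then $\bar g=g_P-\xi\otimes\xi$ and $\nb h=\Pi\nabla h$. Put
$$
\rho=\Rc(\bar g)-E\bar g .
$$

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item[(i)] $\Rb h=\Pi(\Ro h+3F^thF)$ for every symmetric $2$-tensor $h$ on $N$.
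\item[(ii)] The tensor $\rho/\ee$ is tame, and $\|L^{-1}\rho\|_{5/2}\leq C\ee$.
\item[(iii)] There are admissible maps $B_0,B_1$ such that, for every $K$-invariant symmetric $2$-tensor $k$ on $P$ and $h=\Pi k$,
$$
\Pi Lk=\nb^*\nb h-2\Rb h+\ee\,(B_0k+B_1\nabla k).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By O'Neill's formula \cite[Ch.~9]{Besse}, the sectional curvature of $\bar g$ on horizontal orthonormal vectors $U,V$ exceeds that of $g_P$ by $3\langle FU,V\rangle^2$. Evaluating in an eigenbasis of $h$ shows that the two sides of (i) define the same quadratic form.

(ii) Take $h=\bar g$ in (i). We get
$$
\rho=\Pi T_0-3\Pi(F^t\xi\otimes F^t\xi),\qquad T_0=\ee^2|\hat X|^{-2}\sum_i\pi_i^*S,
$$
where $S=3(\nabla X)^t\nabla X-\Ro(X\otimes X)$ is a tensor on $M$. Hence $\rho/\ee$ is tame. Since $|\Pi T_0-T_0|\leq C|T_0\xi|\leq C\ee^2$, we also have $\|\rho-T_0\|\leq C\ee^2$.

The scalar part of $T_0$ is $f_i=\ee^2|\hat X|^{-2}\sigma(x_i)$, with $\sigma=\tr S/\dim M$. For a tangent vector $V$ of $P$, the vector $(d\sigma(V_i))_i$ has norm at most $C|V|$. The vector $(\sigma(x_i))_i$ has norm at most $C/\ee$, and $|d|\hat X|^{-2}(V)|\leq C\ee|V|$. Thus $\Lip(f)\leq C\ee^2$. Applying \eqref{eq:inv2} to $T_0$ and \eqref{eq:inv1} to $\rho-T_0$ gives
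$$
\|L^{-1}\rho\|\leq C(\ee+\ee^{2-\theta})\leq C\ee .
$$
Now (ii) follows from \eqref{eq:schauder}.

(iii) Because $h$ is invariant and $h(\xi,\cdot)=0$,
\begin{align*}
(\nabla_\xi h)(U,V)&=-h(FU,V)-h(U,FV),\\
(\nabla_Uh)(\xi,V)&=-h(FU,V).
\end{align*}
Hence $\nabla h=\nb h+\ee Bh$ with $B$ admissible, and the two summands are pointwise orthogonal. The volume measure of $P$ projects to a constant multiple of $|\hat X|\,d\!\vol_{\bar g}$. Integrating $\langle\nabla h,\nabla h'\rangle$ over $P$, for all symmetric $2$-tensors $h'$ on $N$, we find
\begin{equation}\label{eq:lap}
\Pi\nabla^*\nabla h=\nb^*\nb h-\nb_{\nabla\log|\hat X|}h+\ee^2\Pi B^*Bh .
\end{equation}
Together with (i), this shows that $\Pi Lh$ has the asserted form.

It remains to treat $k-h$. We have $k-h=\hat X\otimes w+w\otimes\hat X$, where
$$
w=|\hat X|^{-1}\big(k\xi-\tfrac12k(\xi,\xi)\xi\big)
$$
is an admissible function of $k$. Since $\nabla^*\nabla\hat X=E\hat X$, the projection $\Pi$ kills all the terms of $\nabla^*\nabla(k-h)$ but the mixed ones:
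$$
\Pi\nabla^*\nabla(k-h)=-2\Pi\sum_a\big(\nabla_a\hat X\otimes\nabla_aw+\nabla_aw\otimes\nabla_a\hat X\big).
$$
This is $\ee$ times an admissible function of $\nabla w$. Finally, the curvature tensor contracted with $\hat X$ is $\ee$ times a block tensor of rank three. So $\Ro(k-h)$ is $\ee$ times an admissible function of $w$.
\end{proof}

\subsection{The gauged Einstein equation}

For a metric $\tilde g=\bar g+h$ on $N$, let $W^c=\tilde g^{ab}(\tilde\Gamma^c_{ab}-\bar\Gamma^c_{ab})$ be its DeTurck vector field, and set
$$
\cF(h)=2\Rc(\tilde g)-\cL_W\tilde g-2E\tilde g .
$$
Write $u=\tilde g^{-1}-\bar g^{-1}$, so that $u=-h-hu$. Shi's formula \cite[Lem.~2.1]{Shi} reads
\begin{equation}\label{eq:shi}
\begin{aligned}
\cF(h)={}&2\rho+\nb^*\nb h+2\Rb u+h(\rho+\Rb u)+(\rho+\Rb u)h\\
&-u^{ab}\nb_a\nb_bh-\mathcal Q,
\end{aligned}
\end{equation}
where
\begin{multline*}
\mathcal Q_{ij}=\tfrac12\tilde g^{ab}\tilde g^{pq}\big(\nb_ih_{pa}\nb_jh_{qb}+2\nb_ah_{jp}\nb_qh_{ib}-2\nb_ah_{jp}\nb_bh_{iq}\\
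-2\nb_jh_{pa}\nb_bh_{iq}-2\nb_ih_{pa}\nb_bh_{jq}\big).
\end{multline*}
Every contraction in $\mathcal Q$ joins one factor $\nb h$ to the other, so no trace occurs.

For a small $K$-invariant symmetric $2$-tensor $k$ on $P$, we define
$$
\cN(k)=\cF(\Pi k)-\Pi Lk .
$$
This is a tensor on $N$. Consequently
\begin{equation}\label{eq:intertwine}
\Pi\big(Lk+\cN(k)\big)=\cF(\Pi k).
\end{equation}

\begin{lemma}\label{lem:N}
We have $\cN(0)=2\rho$. If $\|k\|_{5/2}\leq1/C$, the differential $\cN'_k$ of $\cN$ at $k$ satisfies
\begin{align}
\|\cN'_kv\|_{1/2}&\leq C(\ee+\|k\|_{5/2})\,\|v\|_{5/2},\label{eq:N1}\\
|\cN'_kv|&\leq C(\ee+\|k\|_{5/2})\big(|v|+|\nabla v|+|\nabla^2v|\big)\quad\text{pointwise}.\label{eq:N2}
\end{align}
\end{lemma}

\begin{proof}
Let $h=\Pi k$. In \eqref{eq:shi}, we substitute $2\Rb u=-2\Rb h-2\Rb(hu)$ and $\tilde g^{-1}=\bar g^{-1}+u$. Then we subtract the identity of Lemma~\ref{lem:geometry}(iii). The terms $\nb^*\nb h-2\Rb h$ cancel. What remains is $2\rho$ plus a bounded number of terms of two kinds:
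\begin{itemize}
\item $\ee$ times an admissible function of $k$ or $\nabla k$ (this includes $h\rho+\rho h$);
\item expressions with at least two factors among $h$, $u$, $\nb h$, $\nb^2h$, formed by $*$-products and admissible maps.
\end{itemize}
The tensors $h$, $\nb h=\Pi\nabla h$ and $\nb^2h=\Pi\nabla\nb h$ are sums of admissible functions of $k$, $\nabla k$ and $\nabla^2k$. By Lemma~\ref{lem:product}, the series $u=\sum_{j\geq1}(-h)^j$ converges and $\|u\|_{1/2}\leq C\|k\|_{1/2}$. Its differential in the direction $v$ is $-(1+u)(\Pi v)(1+u)$.

Both estimates now follow from the product rule. For \eqref{eq:N1} we use Lemma~\ref{lem:product}, and for \eqref{eq:N2} the pointwise bounds on $*$-products and admissible maps.
\end{proof}

\begin{proposition}\label{prop:exist}
If $m\geq C$, there is a $K$-invariant symmetric $2$-tensor $k$ on $P$ with $\|k\|_{5/2}\leq C\ee$ such that $h=\Pi k$ is smooth and $\cF(h)=0$.
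\end{proposition}

\begin{proof}
Consider the map $\Psi(k)=-L^{-1}\cN(k)$ on $K$-invariant tensors of class $C^{2,1/2}$. By Lemma~\ref{lem:geometry}(ii), $\|\Psi(0)\|_{5/2}\leq C_1\ee$ for some constant $C_1$. By \eqref{eq:schauder} and \eqref{eq:inv1},
$$
\|L^{-1}T\|_{5/2}\leq C\ee^{-\theta}\|T\|_{1/2}.
$$
So \eqref{eq:N1} shows that $\Psi$ has Lipschitz constant at most $C(1+2C_1)\ee^{1-\theta}$ on the closed ball of radius $2C_1\ee$. As $\theta<1$, this constant is at most $\frac12$ for large $m$.

Hence $\Psi$ is a contraction of the ball and has a fixed point $k$. By \eqref{eq:intertwine}, $\cF(\Pi k)=0$. This is an elliptic system on $N$ with smooth coefficients, so $\Pi k$ is smooth.
\end{proof}

\subsection{The solution is Einstein and \texorpdfstring{$\nu$}{nu}-stable}

Let $k$ and $\tilde g=\bar g+\Pi k$ be given by Proposition~\ref{prop:exist}. The bound on $\tilde g-\bar g$ stated in Theorem~\ref{thm:quotient} holds. The equation $\cF(\Pi k)=0$ says that $\tilde g$ is a shrinking Ricci soliton:
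$$
\Rc(\tilde g)-\tfrac12\cL_W\tilde g=E\tilde g .
$$
In the next two proofs, a tilde marks objects associated with $\tilde g$.

\begin{proposition}\label{prop:einstein}
If $m\geq C$, then $\Rc(\tilde g)=E\tilde g$, the field $W$ is Killing, and $\lambda_1(\tilde g)>2E+\mu$.
\end{proposition}

\begin{proof}
Consider the following operator on functions on $N$:
$$
D\varphi=-\tilde g^{ab}\nb_a\nb_b\varphi=\tilde\Delta\varphi-W\varphi .
$$
If we regard $\varphi$ as a $K$-invariant function on $P$, then, as in \eqref{eq:lap},
$$
D\varphi=\Delta\varphi+\langle\nabla\log|\hat X|,\nabla\varphi\rangle-\langle u,\nabla^2\varphi\rangle .
$$
By \eqref{eq:H2}, $\|(D-\Delta)\varphi\|_{L^2(P)}\leq C\ee(\|\Delta\varphi\|_{L^2(P)}+\|\varphi\|_{L^2(P)})$. We apply Lemma~\ref{lem:kato}(i) with $s=2E+\mu$. For $m\geq C$, we conclude that
\begin{equation}\label{eq:D}
\text{$0$ is simple and is the only eigenvalue of $D$ with real part $\leq2E+\mu$.}
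\end{equation}

By Perelman \cite{Per}, a Ricci soliton on a closed manifold is gradient. So there is a function $f$ with $\Rc(\tilde g)+\tilde\nabla^2f=E\tilde g$, and $Z=W+\tilde\nabla f$ is a Killing field. The function $Zf$ has zero Hessian, and it vanishes at a maximum of $f$. Thus $Zf=0$, that is, $Wf=-|\tilde\nabla f|^2$.

After adding a constant to $f$, the standard soliton identity gives $\tilde\Delta f+|\tilde\nabla f|^2=2Ef$. Therefore $Df=2Ef$, and \eqref{eq:D} forces $f=0$. Hence $\tilde g$ is Einstein and $W=Z$ is Killing.

It follows that $W$ acts skew-symmetrically on each eigenspace of $\tilde\Delta$. Every eigenvalue of $\tilde\Delta$ is then the real part of an eigenvalue of $D$, and \eqref{eq:D} gives $\lambda_1(\tilde g)>2E+\mu$.
\end{proof}

\begin{proposition}\label{prop:stable}
If $m\geq C$, then $\lambda_L(\tilde g)>2E+\mu$.
\end{proposition}

\begin{proof}
We work in the complexified space of $K$-invariant symmetric $2$-tensors in $L^2(P)$. Since $\tau$ permutes the $g_i$ transitively, Lemma~\ref{lem:spec} shows that the spectrum of $L$ on this space consists of the simple eigenvalue $-2E$ and of eigenvalues $\geq2\mu$. By \eqref{eq:N2} and \eqref{eq:H2},
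$$
\|\cN'_kv\|_{L^2}\leq C\ee\big(\|Lv\|_{L^2}+\|v\|_{L^2}\big).
$$
Thus Lemma~\ref{lem:kato} applies to $A=L+\cN'_k$ for $m\geq C$, with $s=\mu$ and $r=1$.

The linearization of $2\Rc$ at $\tilde g$ equals $\tilde\Delta_L$ up to a Lie derivative of $\tilde g$ \cite[1.174]{Besse}. Differentiating \eqref{eq:intertwine} therefore gives
\begin{equation}\label{eq:lin}
\Pi Av=(\tilde L-\cL_W)\Pi v+\cL_{V}\tilde g
\end{equation}
for some vector field $V$ on $N$ depending on $v$.

Let $U$ be the complex span of $\tilde g$ and of the TT-eigentensors of $\tilde L$ with eigenvalue $\leq\mu$. Its elements are divergence-free, so $U$ is orthogonal in $L^2(N,\tilde g)$ to every $\cL_V\tilde g$. The self-adjoint operator $\tilde L$ and the skew-adjoint operator $\cL_W$ commute and preserve $U$. Hence the eigenvalues of $A_U=(\tilde L-\cL_W)|_U$ have real part $\leq\mu$.

Let $\Phi v$ be the orthogonal projection of $\Pi v$ onto $U$. The map $\Phi$ is bounded and onto, and \eqref{eq:lin} gives $\Phi A=A_U\Phi$. By Lemma~\ref{lem:kato}(ii), $\dim U\leq1$. So $U$ is spanned by $\tilde g$, and $\tilde L>\mu$ on TT-tensors.
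\end{proof}

Propositions~\ref{prop:exist}, \ref{prop:einstein} and \ref{prop:stable} prove Theorem~\ref{thm:quotient}.

\section{Free circle actions on \texorpdfstring{$\Ee$}{E8}}\label{sec:E8}

Let $G=\Ee$, endowed with minus its Killing form, so that $E=\frac14$. This metric is $\nu$-stable \cite{Koiso,CaoHe}. We recall the reason. On the isotypic component of a representation $\pi\otimes\pi'$ of $G\times G$, the operator $\Delta_L$ acts by the average of the Casimir eigenvalues of $\pi$ and $\pi'$. A non-trivial irreducible representation of $G$ has Casimir eigenvalue at least $1$, with equality only for the adjoint representation (see the table of Casimir eigenvalues in \cite[\S3]{LT}). Neither the trivial nor the adjoint representation occurs in the trace-free part of $\operatorname{Sym}^2\mathfrak e_8$. Thus $\lambda_1=1$ and $\lambda_L>\frac12$.

\subsection{The actions}

Fix a maximal torus $T$ of $G$. The group $\Lambda=\operatorname{Hom}(S^1,T)$ is the $E_8$ lattice. It carries an integral quadratic form $Q$, invariant under the Weyl group, which takes the value $1$ on coroots. Choose two orthogonal coroots $\alpha,\beta$. For each of the infinitely many solutions of
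$$
a^2-2b^2=1
$$
in positive integers, we set $p=a\alpha$ and $q=b(\alpha+\beta)$. Then
\begin{equation}\label{eq:pell}
Q(p)-Q(q)=1 .
\end{equation}
We let $S^1$ act isometrically on $G$ by $z\cdot x=p(z)\,x\,q(z)^{-1}$, and denote the generator by $X_a$.

\begin{lemma}\label{lem:free}
These actions are free. They satisfy \eqref{eq:kappa} with one constant $\kappa$, and $\min|X_a|\to\infty$ as $a\to\infty$.
\end{lemma}

\begin{proof}
If the action is not free, some $z$ of prime order $\ell$ has a fixed point. Then $p(z)$ and $q(z)$ are conjugate in $G$, hence under an element $w$ of the Weyl group. This means that $p-wq\in\ell\Lambda$. So $Q(p)\equiv Q(q)\pmod\ell$, which contradicts \eqref{eq:pell}.

Regard $\Lambda$ as a lattice in the Lie algebra of $T$. As $a\to\infty$,
$$
a^{-1}|X_a(x)|=\big|\alpha-\tfrac ba\Ad_x(\alpha+\beta)\big|\longrightarrow\big|\alpha-\tfrac1{\sqrt2}\Ad_x(\alpha+\beta)\big|
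$$
uniformly in $x$. The adjoint orbit of $\alpha$ meets the Lie algebra of $T$ in a subset of $\Lambda$, and $(\alpha+\beta)/\sqrt2\notin\Lambda$. Hence the limit is a positive function on $G$. No $X_a$ has zeros, so both remaining assertions follow.
\end{proof}

\subsection{The topology of the quotients}

Let $Y_a$ be the quotient of $G$ by the action above. It is a closed simply connected manifold of dimension $247$. We have $\pi_2(Y_a)\simeq\Z$ and $\pi_n(Y_a)\simeq\pi_n(G)$ for $n\geq3$. The Euler class $e$ of the bundle $G\to Y_a$ generates $H^2(Y_a;\Z)$.

\begin{proposition}\label{prop:finite}
The manifolds $Y_a$ belong to finitely many diffeomorphism types.
\end{proposition}

\begin{proof}
Up to homotopy there is a fibration $G\to Y_a\to BS^1$. It is the pullback of the diagonal map $BG\to BG\times BG$ under the map induced by $(p,q)$. The primitive generators $y_3,y_{15},\dots,y_{59}$ of $H^*(G;\Q)$ are therefore transgressive. The generator of $H^3(G;\Z)$ transgresses to $\pm(Q(p)-Q(q))e^2=\pm e^2$; see \cite{Esch}. Since $H^4(G;\Z)=0$, we get $H^4(Y_a;\Z)=0$.

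The minimal model of $Y_a$ is generated by $e$ and the $y_n$, with
$$
de=0,\qquad dy_3=e^2,\qquad dy_n=c_ne^{(n+1)/2}\quad(n>3)
$$
for some $c_n\in\Q$. Replacing $y_n$ by $y_n-c_ne^{(n-3)/2}y_3$ makes every generator of degree $n>3$ closed.

Now consider the Postnikov tower $Y_a^{(n)}$ of $Y_a$. We have $Y_a^{(2)}=K(\Z,2)$, and the next $k$-invariant is $\pm e^2$ because $H^4(Y_a;\Z)=0$. For $n>3$, the $k$-invariant lies in the finitely generated group $H^{n+1}(Y_a^{(n-1)};\pi_n(G))$. It vanishes rationally by the previous paragraph, so it lies in the finite torsion subgroup. By induction, there are only finitely many homotopy types $Y_a^{(n)}$ for each $n$. A simply connected complex of dimension $247$ is determined up to homotopy by its stage $n=248$. So the $Y_a$ have finitely many homotopy types.

In the left trivialization of $TG$, the circle acts on the fibre by $\Ad_{q(z)}$. Hence $TY_a\oplus\R\simeq TG/S^1$ is pulled back from $BS^1$. Its Pontryagin classes are multiples of the classes $e^{2j}$, $j\geq1$, and these vanish.

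Closed simply connected smooth manifolds of dimension at least $5$, with a given homotopy type and given rational Pontryagin classes, fall into finitely many diffeomorphism types (\cite{Nov}; see also \cite[\S13]{Sul}). This finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:finite}, there is a sequence $a_j\to\infty$ such that all the $Y_{a_j}$ are diffeomorphic. A diffeomorphism $Y_{a_1}\to Y_{a_j}$ preserves the Euler class up to sign. After reversing the $j$-th action if necessary, it lifts to an isomorphism of principal circle bundles. We thus obtain a diffeomorphism $\phi_j$ of $G$ conjugating the first action to the $j$-th.

The group $K$ in \eqref{eq:K} is defined in terms of the circle action alone. So $\phi_j\times\dots\times\phi_j$ conjugates the corresponding groups acting on $G^m$. Consequently, for each $m$, the quotients $G^m/K$ associated with the $a_j$ are all diffeomorphic to one manifold $N$. Its dimension is $248m-1$, and $\pi_1(N)\simeq K/K_0\simeq\Z_{2m}$.

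Take $\kappa$ from Lemma~\ref{lem:free}, and fix a power $m\geq m_0(G,\kappa)$ of $2$. Theorem~\ref{thm:quotient} applies to all the actions with this same $m$. It provides metrics $\tilde g_j$ on $N$ with
$$
\Rc(\tilde g_j)=\tfrac14\tilde g_j,\qquad\lambda_L(\tilde g_j)>\tfrac12+\mu,\qquad\lambda_1(\tilde g_j)>\tfrac12+\mu .
$$

The quotient metrics $\bar g_j$ have uniformly bounded curvature by O'Neill's formula. So do the $\tilde g_j$, by the $C^2$ estimate in Theorem~\ref{thm:quotient}. The orbits of $K_0$ have length at least $2\pi\min|X_{a_j}|$, which tends to infinity. Hence $\vol(N,\bar g_j)\to0$, and therefore $\vol(N,\tilde g_j)\to0$.

Passing to a subsequence, we may assume that the volumes are pairwise distinct. The metrics $\tilde g_j$ have the same Einstein factor, so no two of them are homothetic. This proves Theorem~\ref{thm:main}. Corollary~\ref{cor:main} follows from it and from the results of \cite{Kr} and \cite[\S2]{SS} recalled in the introduction. \qed

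\end{document}
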